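\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}
\title[Skew products without domination]{Skew products of coupled quadratic polynomials without domination}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D25, 37C40, 37E05}

\begin{abstract}
We prove that any number of weakly coupled chaotic quadratic maps, forced through a typical smooth function, have only positive Lyapunov exponents almost everywhere and finitely many absolutely continuous ergodic measures. The driving system need not dominate the fibres, or even expand, and no small value of the coupling is excluded.
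\end{abstract}
\maketitle

\section{Introduction}

We consider quadratic maps which are weakly coupled to each other and weakly forced by another dynamical system. Let $Q_1,\ldots,Q_N$ be polynomials of the form $Q(x)=a-x^2$, $a\in(1,2)$, each satisfying
\begin{equation}\label{eq:CE}
\liminf_{n\to\infty}\frac1n\log|(Q^n)'(a)|>0,\qquad
\lim_{n\to\infty}\frac1n\log|Q^n(0)|=0 .
\end{equation}
These are the Collet--Eckmann and slow recurrence conditions. They hold when $0$ is strictly pre-periodic, and for Lebesgue almost every $a$ such that $Q$ has no attracting cycle \cite{AM}. Choose $r_i<2$ with $Q_i([-r_i,r_i])\subset(-r_i,r_i)$, and put
$$f=Q_1\times\cdots\times Q_N,\qquad I=\prod_{i=1}^N[-r_i,r_i].$$

Let $M$ be a compact subset of a torus $\T^q$, let $g:M\to M$ be a Borel map, and let $m$ be an ergodic $g$-invariant probability measure. We assume only that there are $\tau,\kappa>0$ such that for all $\theta_*\in\T^q$, $\rho>0$ and $n\ge1$,
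\begin{equation}\label{eq:D}
m(B(\theta_*,\rho))\le\tau\rho^\kappa,\qquad
m\{\theta:\dist(g^n\theta,\theta)<\rho\}\le\tau n^\tau\rho^\kappa .
\end{equation}
Expanding maps, Anosov diffeomorphisms, mixing Collet--Eckmann maps and Diophantine translations, with their natural measures, are examples; see \S\ref{subsec:base}. The maps to be studied are
$$F(\theta,x)=\big(g(\theta),\,f(x)+\alpha u(\theta,x)+\beta\phi(\theta)\big),
\qquad(\theta,x)\in M\times I,$$
where $u$ is the {\em coupling} and $\phi:\T^q\to\R^N$ is the {\em forcing function}.

The first example of this type is due to Viana \cite{V}. He obtained two positive Lyapunov exponents for $N=1$, $u=0$, a pre-periodic critical point, $\phi(\theta)=\sin2\pi\theta$ and $g(\theta)=d\theta$ with $d\ge16$. Alves \cite{A} constructed absolutely continuous invariant measures for these maps. Buzzi, Sester and Tsujii \cite{BST} reached $d\ge2$, and Huang and Shen \cite{HS} then allowed any non-constant real-analytic $\phi$. Non-integer slopes were treated in \cite{S1}, and sufficiently high iterates of quadratic maps were used as bases in \cite{S2,GS}.

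In all these works the fibre is one-dimensional and the expansion of $g$ dominates that of $f$. Domination keeps the images of horizontal curves nearly horizontal, and the returns to the critical set are estimated along these curves. It is also assumed in Tsujii's theory of generic surface endomorphisms \cite{T}. It fails in very simple cases, for instance when $g$ has a fixed point whose multiplier is close to $1$. The curves then become steep and fold, and their contacts with the critical set are no longer under control. On the other hand, no rates have to be compared when the forcing is replaced by independent noise \cite{BV,Sh}.

Our aim is to show that for a typical forcing function one can dispense with domination, with expansion of the base, and with the restriction $N=1$. To say what typical means, let
\begin{equation}\label{eq:Phi}
\Phi(\theta)=\sum_{\nu\in\Z^q}\sigma_\nu
\big(\xi_\nu\cos2\pi\nu\cdot\theta+\xi'_\nu\sin2\pi\nu\cdot\theta\big),
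\qquad\sigma_\nu=e^{-\log^2(2+|\nu|)},
\end{equation}
where $\xi_\nu,\xi'_\nu$ are independent standard Gaussian vectors in $\R^N$. Almost surely $\Phi$ is $C^\infty$. It is drawn once, and the dynamics is then deterministic. For $\eta\in(0,1)$, let $\mathcal U_\eta$ be the set of $\mathbb C^N$-valued maps which are holomorphic and bounded by $1/\eta$ on the complex $\eta$-neighborhood of $M\times I$, and real at real points. Let $P$ be the product of $m$ and Lebesgue measure on $I$.

\begin{thm}\label{thm:main}
There are $\chi>0$ and $\gamma>0$, depending only on $f$, with the following property. Let $(g,m)$ satisfy \eqref{eq:D}, let $\phi_0:\T^q\to\R^N$ be continuous, and let $\phi=\phi_0+\Phi$. Then almost surely, for every $\eta\in(0,1)$ there is $\alpha_0>0$ such that for all
$$0<\alpha<\alpha_0,\qquad\alpha^{1+\gamma}\le\beta\le\alpha,\qquad u\in\mathcal U_\eta,$$
the map $F$ sends $M\times I$ into itself and the following hold.
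\begin{enumerate}
\item At $P$-almost every point, the $N$ Lyapunov exponents in the $x$-direction exist and are at least $\chi$.
\item $F$ has finitely many ergodic invariant probability measures which are absolutely continuous with respect to $P$. Their basins cover $P$-almost all of $M\times I$.
\end{enumerate}
\end{thm}

Since $\phi_0$ is arbitrary, the forcing functions with this property are prevalent \cite{HSY}, and hence dense, in $C^r(\T^q,\R^N)$ for each $0\le r\le\infty$. The order of the quantifiers matters: a single $\phi$ serves all small $\alpha$ and all analytic couplings $u$. Thus no parameters are excluded, and the conclusion persists under analytic perturbation of the fibre maps. The $N$ quadratic maps may interact through $u$ in any pattern.

\begin{cor}\label{cor:main}
Let $g$ be a $C^2$ expanding circle map, however weak its expansion, or a topologically mixing Collet--Eckmann quadratic map on its dynamical core. For $\phi,\alpha,\beta,u$ as in Theorem~\ref{thm:main}, Lebesgue almost every point of $M\times I$ has $N+1$ positive Lyapunov exponents and lies in the basin of one of finitely many absolutely continuous invariant probability measures.
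\end{cor}

The proof uses no curves. Along most base orbits of length $n$, the values of $\phi$ contain independent noise of size $e^{-\log^3n}$. This noise fades as $n$ grows, so we argue by induction on time scales. The quantity carried by the induction bounds the total depth of the returns to the critical set for most points of {\em every} small cube in the fibre. At the next scale the noise is needed only at the junctions between time blocks. The resulting large deviation estimate is strong enough to pay for a much finer family of cubes; see Lemma~\ref{lem:step}. A high moment estimate, Proposition~\ref{prop:transfer}, then converts these statements about noise into statements about one function $\phi$ and all parameters at once.

Varying a sampling function at ever finer scales is an idea from the theory of Schr\"odinger operators; see Chan \cite{Ch} and Chulaevsky \cite{Chu}. Beating a count of configurations by many independent coincidences is in the spirit of \cite{T}. We also use bound periods as in \cite{BC,BV}, and hyperbolic times as in \cite{A,ABV}.

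Let us point out the limits of the result. Some forcing is necessary: if $\beta=0$, a constant $u$ can give each $Q_i$ an attracting cycle, by density of hyperbolicity. For the same reason no analytic $\phi$ has the property in the theorem, since $u$ may cancel it. A prescribed analytic forcing such as $\alpha\sin2\pi\theta$ is covered only after adding the higher order term $\alpha^{1+\gamma}\phi$, so the theorem does not contain that of \cite{HS}. We do not know whether this term can be dropped when $g$ is expanding but not dominating. Nor do we treat feedback of $x$ on $\theta$.

{\em Note.} We write $\theta_j=g^j\theta$ and $F^n(\theta,x)=(\theta_n,f_n(\theta,x))$. The coordinates of $x$ are $x^1,\ldots,x^N$, and $\langle x\rangle=\min_i|x^i|$. Lebesgue measure is denoted by $|\cdot|$, and $Y_\theta$ is the fibre over $\theta$ of a set $Y\subset M\times I$. We put $L=\log(1/\alpha)$.

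{\em Note.} We fix $\eta$ and a number $A\ge1$, which will be a bound for $|\phi|$. The constants $\lambda,\gamma,\chi,b$ below depend only on $f$. Constants $C$, and the meaning of ``$\alpha$ small'' and ``$n$ large'', may also depend on the base, on $\eta$ and on $A$. They never depend on $\alpha,\beta,u$ or $\theta$.

\section{Preliminaries}

\subsection{Recurrence in the base}\label{subsec:base}

For a Diophantine translation we have $\dist(g^n\theta,\theta)\ge cn^{-\tau}$, which gives \eqref{eq:D} at once. The other examples come from the following lemma.

\begin{lem}\label{lem:base}
Suppose that $g$ is Lipschitz, that $m$ satisfies the first inequality in \eqref{eq:D}, and that correlations of Lipschitz functions decay exponentially. Then \eqref{eq:D} holds, possibly with other constants.
\end{lem}

\begin{proof}
Cover $\T^q$ by $O(s^{-q})$ balls of radius $s$ whose triples have bounded overlap. Let $0\le h_i\le1$ be $1/s$-Lipschitz, equal to $1$ on the double of the $i$th ball, and supported in its triple. For some $c>0$,
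$$m\{\dist(g^n\theta,\theta)<s\}\le\sum_i\int h_i\cdot h_i\circ g^n\,dm
\le Cs^\kappa+Cs^{-q-2}e^{-cn}.$$
Let $\Lambda\ge2$ be a Lipschitz constant of $g$. For small $\rho$, let $n_0$ be the integer part of $\log(1/\rho)/(6\log\Lambda)$, and let $n'$ be the least multiple of $n$ with $n'\ge n_0$. Then $n'=n$ or $n'<2n_0$. So $\dist(g^n\theta,\theta)<\rho$ implies $\dist(g^{n'}\theta,\theta)<\Lambda^{2n_0}\rho\le\rho^{2/3}$. Apply the displayed bound to $n'$, with $s=\max(\rho^{2/3},e^{-cn_0/(q+3)})$.
\end{proof}

The hypotheses of the lemma are classical for the SRB measure of a $C^2$ expanding map or a transitive $C^2$ Anosov diffeomorphism, the manifold being embedded in a torus. They also hold for a topologically mixing Collet--Eckmann quadratic map, which has exponential decay of correlations and an invariant density in $L^p$ for $p<2$; see \cite{KN,MS}.

\subsection{Expansion along pseudo-orbits}

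In this subsection $Q$ is any one of the $Q_i$. By a theorem of Nowicki \cite{N}, the first condition in \eqref{eq:CE} gives $\lambda\in(1,2)$ such that $|(Q^p)'(y)|\ge\lambda^p$ whenever $y\in\R$ and $Q^p(y)=y$. We take the same $\lambda$ for all $i$, and define
$$\gamma=\frac{\log\lambda}{40},\qquad\delta=\alpha^{1-2\gamma}.$$
The next lemma is well known.

\begin{lem}\label{lem:closest}
If $|Q^j(y)|\ge|Q^n(y)|$ for all $0\le j<n$, then $|(Q^n)'(y)|\ge\lambda^n$.
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Suppose that $|Q^j(y)|=|Q^n(y)|$ for some $j<n$. Then $Q^n(y)$ is fixed by $Q^{n-j}$, so $|(Q^{n-j})'(Q^jy)|\ge\lambda^{n-j}$ by symmetry. The induction hypothesis gives $|(Q^j)'(y)|\ge\lambda^j$, and we are done.

The set where all the inequalities are strict is open and bounded, and contains no critical point of $Q^n$. The end points of its components fall under the previous case. The minimum principle for maps with negative Schwarzian derivative completes the proof.
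\end{proof}

\begin{lem}\label{lem:pseudo}
There is $\chi>0$ such that the following holds for $\alpha$ small. Let $E=A+1/\eta$, and let $y_0,\ldots,y_n\in[-r_i,r_i]$ satisfy $|y_{j+1}-Q(y_j)|\le E\alpha$ and $|y_j|\ge\delta$ for $0\le j<n$. Then
$$\prod_{j=0}^{n-1}2|y_j|\ge\alpha^{1-\gamma}e^{4\chi n}.$$
\end{lem}

\begin{proof}
Let $c_k=Q^k(0)$ and $D_k=|(Q^k)'(c_1)|$. Let $\delta_0>0$ be small, depending only on $f$. In this proof $C$ and $C_1$ depend only on $f$, and not on $\delta_0$.

{\em Bound periods.} Suppose that $\delta\le|y_0|<\delta_0$. Put $t=y_0^2+E\alpha\le2\delta_0^2$, and let $p$ be minimal with $D_p\ge t^{-1+\gamma/2}$. By \eqref{eq:CE}, if $\delta_0$ is small then
$$p+1\le C_1\log(1/t),\qquad|c_k|\ge t^{\gamma/4}\quad(1\le k\le p).$$
The numbers $d_k=|y_k-c_k|$ satisfy $d_1\le t$ and
$$\frac{d_{k+1}}{D_k}\le\Big(1+\frac{d_k}{|c_k|}\Big)\frac{d_k}{D_{k-1}}+\frac t{D_k}.$$
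Since $\sum D_k^{-1}<\infty$, induction on $k\le\min(p,n)$ gives
$$d_k\le CtD_{k-1}\le Ct^{\gamma/2},\qquad
\sum_{j=1}^k\frac{d_j}{|c_j|}\le Cpt^{\gamma/4}\le\frac12 .$$
Hence
\begin{equation}\label{eq:bound}
\prod_{j=0}^k2|y_j|\ge|y_0|D_k\qquad(0\le k\le\min(p,n)).
\end{equation}
We have $|y_0|\ge t^{1-\gamma}$. Indeed, either $y_0^2\ge t/2$, or else $t\le2E\alpha$ and we use $|y_0|\ge\alpha^{1-2\gamma}$. So the product over a complete bound period $\{0,\ldots,p\}$ is at least
\begin{equation}\label{eq:gain}
t^{-\gamma/2}\ge4e^{\gamma(p+1)/(4C_1)}.
\end{equation}
We now fix $\delta_0$.

{\em Free periods.} By Ma\~n\'e's theorem \cite[Chapter III]{MS}, there are $K\in(0,1)$ and $\lambda_0>1$ such that the derivative along $k$ iterates of $Q$ outside $(-\delta_0,\delta_0)$ is at least $K\lambda_0^k$. Choose $k_0$ with $K\lambda_0^{k_0}\ge4$. As $\alpha\to0$, pseudo-orbits of length at most $k_0$ accumulate on true orbits. Consider a run of $k\le k_0$ consecutive indices with $|y_j|\ge\delta_0$. For $\alpha$ small, the product over the run is at least $K/2$, and at least $2$ if $k=k_0$. If the next point lies in $(-\delta_0,\delta_0)$, the product is at least $1/2$, by Lemma~\ref{lem:closest}. Therefore a run of any length $k$ contributes at least $\frac K42^{k/k_0}$, and at least $\frac142^{k/k_0}$ if the next point lies in $(-\delta_0,\delta_0)$.

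Divide $\{0,\ldots,n-1\}$ into alternating free and bound periods. The factor $4$ in \eqref{eq:gain} cancels the factor $1/4$ of the preceding free period. If the last bound period is incomplete, use \eqref{eq:bound}. The whole product is thus at least $c\,\delta e^{4\chi n}$, with $c,\chi>0$ depending only on $f$. Finally $c\,\delta\ge\alpha^{1-\gamma}$ for $\alpha$ small.
\end{proof}

\subsection{The cost of a return}

A sequence $v=(v_j)$ in $\R^N$ is called {\em admissible} if $|v_j|\le A$ for all $j$. Given such a sequence and $(\theta,x)\in M\times I$, define
\begin{equation}\label{eq:orbit}
x_0=x,\qquad x_{j+1}=f(x_j)+\alpha u(\theta_j,x_j)+\beta v_j .
\end{equation}
For $\alpha$ small these points stay in $I$. The orbits of $F$ correspond to $v_j=\phi(\theta_j)$. Put
$$V(\theta,x)=Df(x)+\alpha D_xu(\theta,x),\qquad\Delta(\theta,x)=|\det V(\theta,x)|.$$
Let $\zeta(t)=\min(1,\max(0,2-t))$, and define the {\em cost}
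$$\psi(\theta,x)=L\,\zeta\big(\langle x\rangle/\delta\big)+\log^+\frac{\delta^N}{\Delta(\theta,x)}\in[0,\infty].$$
Along \eqref{eq:orbit} we write $V_j=V(\theta_j,x_j)$ and $\psi_j=\psi(\theta_j,x_j)$, and we put
$$S_n=S_n(\theta,v,x)=\sum_{j=0}^{n-1}\psi_j .$$

\begin{lem}\label{lem:cost}
The following hold for $\alpha$ small.
\begin{enumerate}
\item[(a)] $\psi(\theta,x)=0$ if $\langle x\rangle\ge2\delta$.
\item[(b)] $|\{x\in I:\psi(\theta,x)>L+t\}|\le Ce^{-t/N}$ for all $\theta$ and all $t\ge0$.
\item[(c)] $\|(V_{n-1}\cdots V_0)^{-1}\|\le\alpha^{-1}\exp\big(-2\chi n+(N+2)S_n\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $\langle x\rangle\ge\delta$, then $\|\alpha Df(x)^{-1}D_xu\|\le C\alpha^{2\gamma}$. So $\Delta\ge(2\delta)^N/2\ge\delta^N$.

(b) The $N$th derivative of $\det V$ in the direction $(1,\ldots,1)$ equals $(-2)^NN!+O(\alpha)$, so it has modulus at least $1$. If $|h^{(N)}|\ge1$ on an interval, then $|\{|h|<s\}|\le Cs^{1/N}$. By Fubini's theorem, $|\{x\in I:\Delta<e^{-t}\}|\le Ce^{-t/N}$.

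(c) Suppose first that $\langle x_j\rangle\ge\delta$ for all $j<n$. The matrix $\Lambda_{k,l}=Df(x_{l-1})\cdots Df(x_k)$ is diagonal, so Lemma~\ref{lem:pseudo} gives
$$\|\Lambda_{k,l}^{-1}\|\le\alpha^{\gamma-1}e^{-4\chi(l-k)}.$$
If $w_{j+1}=V_jw_j$ for all $j$, then
$$w_k=\Lambda_{k,n}^{-1}w_n-\alpha\sum_{j=k}^{n-1}\Lambda_{k,j+1}^{-1}D_xu(\theta_j,x_j)\,w_j .$$
Hence $h=\max_ke^{2\chi(n-k)}|w_k|$ satisfies $h\le\alpha^{\gamma-1}|w_n|+C\alpha^\gamma h$. This gives $|w_0|\le\alpha^{-1}e^{-2\chi n}|w_n|$.

In general, cut the orbit at the times $j$ with $\langle x_j\rangle<\delta$. At such a time $\psi_j\ge L$ and $\|V_j^{-1}\|\le C/\Delta\le C\alpha^{1-N}e^{\psi_j}$. Each cut also creates one more segment of the first kind, which costs a factor $\alpha^{-1}$. So the total loss due to the cut is at most $Ce^{2\chi}\alpha^{-N}e^{\psi_j}\le e^{(N+2)\psi_j}$.
\end{proof}

\subsection{Inverse branches}\label{subsec:hyp}

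Here $|\phi|\le A$ and $v_j=\phi(\theta_j)$. Put $b=\chi/(5(N+2))$. Let $H_n$ be the set of $(\theta,x)\in M\times I$ for which $n$ is a {\em hyperbolic time}, in the sense that
$$\sum_{j=n-k}^{n-1}\psi_j\le bk\qquad\text{for all }1\le k\le n .$$

\begin{lem}\label{lem:pliss}
If $S_T\le bT/2$ at a point, then the point has at least $T/2$ hyperbolic times in $\{1,\ldots,T\}$.
\end{lem}

\begin{proof}
Take the largest non-hyperbolic $n\le T$, and a $k$ for which the inequality fails. Remove $(n-k,n]$ and repeat below $n-k$. The removed intervals are disjoint and cover all non-hyperbolic times. Their total length is at most $S_T/b$.
\end{proof}

\begin{lem}\label{lem:branch}
Let $\alpha$ be small and $(\theta,x)\in H_n$. Then $f_n(\theta,\cdot)$ has a smooth inverse branch on $B(x_n,\alpha^5)$ which sends $x_n$ to $x$. Its image has diameter at most $e^{-\chi n}$, and its Jacobian varies by a factor of at most $2$.
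\end{lem}

\begin{proof}
For $0\le l<k\le n$, let $G_{k,l}=V_{n-k}^{-1}\cdots V_{n-l-1}^{-1}$. By Lemma~\ref{lem:cost}(c),
$$\|G_{k,l}\|\le\alpha^{-1}e^{-2\chi(k-l)+\chi k/5}.$$
The points $x_{n-k}+z_k$ form an orbit if $z_{k-1}=V_{n-k}z_k+R_k(z_k)$ for $1\le k\le n$. Here $R_k$ is a Taylor remainder, with $R_k(0)=0$ and $\|DR_k(z)\|\le C|z|$. These equations are equivalent to
$$z_k=G_{k,0}z_0-\sum_{l=1}^kG_{k,l-1}R_l(z_l),\qquad1\le k\le n .$$
Fix $|z_0|\le\alpha^5$, and use the norm $\max_{k\ge1}e^{\chi k}|z_k|$. The first term on the right has norm at most $\alpha^4$. On the ball of radius $\alpha^3$, the second term has Lipschitz constant at most $C\alpha^2\sup_kke^{-4\chi k/5}<1/2$. So this ball contains a unique solution, which depends continuously on $z_0$. Along it,
$$\big\|V_{n-k}^{-1}V(\theta_{n-k},x_{n-k}+z_k)-\mathrm{Id}\big\|\le C\alpha^2e^{-4\chi k/5}.$$
Thus $f_n(\theta,\cdot)$ is a local diffeomorphism at $x+z_n$, and its Jacobian there is $1+O(\alpha^2)$ times its Jacobian at $x$. The map $x_n+z_0\mapsto x+z_n$ is the required branch.
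\end{proof}

Partition $\R^N$ into cubes of side $\alpha^6$. For $(\theta,x)\in H_n$, the image under this branch of the cube containing $x_n$ will be called an {\em $n$-cell over $\theta$}. Two inverse branches over a cube coincide if they agree at one point. So the $n$-cells over $\theta$ are pairwise disjoint. They cover $(H_n)_\theta$ and lie in a fixed bounded set. Summing over the cells and using the invariance of $m$, we obtain $C_\alpha$, independent of $n$, such that
\begin{equation}\label{eq:density}
P(H_n\cap F^{-n}Y)\le C_\alpha P(Y)\qquad\text{for every Borel set }Y .
\end{equation}

\section{Typical forcing functions}

We show that an event which is unlikely under weak independent noise is rare along the orbits of $g$, and that this holds simultaneously for exponentially many events. Put
$$\eps_n=e^{-\log^3n}.$$
A {\em noisy sequence of length $n$} is a random sequence $v_j=\bar v_j+\eps_n\omega_j$, $0\le j<n$. Here the $\bar v_j\in\R^N$ are arbitrary fixed vectors, and the $\omega_j$ are independent standard Gaussian vectors.

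\subsection{Values at separated points}

\begin{lem}\label{lem:gauss}
Let $\rho<1/2$, and let $X\subset\T^q$ be a $\rho$-separated set. Then all eigenvalues of the covariance matrix of $(\Phi(p))_{p\in X}$ are at least $C^{-1}e^{-4\log^2(1/\rho)}$.
\end{lem}

\begin{proof}
The coordinates of $\Phi$ are independent, so we may take $N=1$. For real numbers $t_p$, the variance of $\sum t_p\Phi(p)$ is
$$s^2=\sum_\nu\sigma_\nu^2\Big|\sum_pt_pe^{2\pi i\nu\cdot p}\Big|^2 .$$
Fix a Gevrey function $h$ supported in the open unit ball of $\R^q$, with $h(0)=1$ and $|\hat h(\xi)|\le Ce^{-|\xi|^{1/2}}$. Let $h_p(\theta)=h((\theta-p)/\rho)$, regarded as a function on $\T^q$. Then $t_p=\sum_{p'}t_{p'}h_p(p')$. Expanding $h_p$ in a Fourier series and applying the Cauchy--Schwarz inequality, we get
$$t_p^2\le s^2\rho^{2q}\sum_\nu\sigma_\nu^{-2}|\hat h(\rho\nu)|^2 .$$
Since $2+|\nu|\le(2+\rho|\nu|)/\rho$, we have $\sigma_\nu^{-2}\le e^{4\log^2(1/\rho)}e^{4\log^2(2+\rho|\nu|)}$. Hence $t_p^2\le Cs^2\rho^qe^{4\log^2(1/\rho)}$. Now sum over the at most $C\rho^{-q}$ points of $X$.
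\end{proof}

\subsection{From noise to forcing}

\begin{prop}\label{prop:transfer}
Given a positive integer $B$, the following holds for $n$ large. Let $\mathcal E$ be a family of at most $\exp(n^B)$ Borel subsets of $M\times(\R^N)^n$. Suppose that
$$\Prob\big((\theta,v)\in E\big)\le n^{-3}$$
for every $E\in\mathcal E$, every $\theta\in M$ and every noisy sequence $v$ of length $n$. Then with probability at least $1-e^{-n}$, the function $\phi=\phi_0+\Phi$ satisfies
$$m\big\{\theta:\big(\theta,(\phi(\theta_j))_{0\le j<n}\big)\in E\big\}\le2n^{-2}
\qquad\text{for all }E\in\mathcal E .$$
\end{prop}

\begin{proof}
Let $K=2n^B$ and $\rho=n^{-B'}$, where the constant $B'$ is so large that
$$\tau n^{\tau+2}\rho^\kappa\le n^{-2},\qquad\tau Kn^2\rho^\kappa\le n^{-2}/2 .$$
Call $\theta$ {\em separated} if $\dist(\theta_i,\theta_j)\ge\rho$ for $0\le i<j<n$. By \eqref{eq:D}, the other points form a set of measure at most $n^{-2}$. Fix $E\in\mathcal E$, and let $Y(\phi)$ be the set of separated $\theta$ for which $(\theta,(\phi(\theta_j)))\in E$. Call $(\theta^{(1)},\ldots,\theta^{(K)})$ {\em separated} if the $Kn$ points $\theta^{(k)}_j$, $0\le j<n$, are at mutual distance at least $\rho$. Let $X(\phi)$ be the $m^K$-measure of the set of separated tuples in $Y(\phi)^K$.

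Suppose that $m(Y(\phi))>n^{-2}$, and choose the entries of a tuple one at a time. At each step, the entries already chosen forbid a set of measure at most $\tau Kn^2\rho^\kappa$. Hence $X(\phi)\ge(n^{-2}/2)^K$.

On the other hand, fix a separated tuple. By Lemma~\ref{lem:gauss}, for $n$ large the Gaussian vector $(\phi(\theta^{(k)}_j))_{k,j}$ has covariance at least $\eps_n^2\,\mathrm{Id}$. So it has the law of $\bar v+\eps_n\omega$, where $\omega$ is standard Gaussian and $\bar v$ is independent of $\omega$. Given $\bar v$, we have $K$ independent noisy sequences. Thus the tuple lies in $Y(\phi)^K$ with probability at most $n^{-3K}$. By Fubini's theorem, the expectation of $X(\phi)$ is at most $n^{-3K}$. Therefore
$$\Prob\big(m(Y(\phi))>n^{-2}\big)\le(2/n)^K\le e^{-2n^B}.$$
Summing over $E\in\mathcal E$ proves the proposition.
\end{proof}

\section{Returns to small neighborhoods of the critical set}

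Let $\mathcal Q_n$ be the set of those cubes of the standard grid of side $e^{-n^{1/10}}$ in $\R^N$ which meet $I$. For $\theta\in M$ and $v$ admissible, let $W_n(\theta,v)$ be the least $w\ge0$ such that
$$\big|\{x\in J\cap I:\min(S_n(\theta,v,x),n^2)>w\}\big|\le\frac{|J|}n
\qquad\text{for every }J\in\mathcal Q_n .$$
Then $W_n\le n^2$. It will be important that $S_n$ and $W_n$ depend on $v$ only through $v_0,\ldots,v_{n-2}$. We write $W_n(\theta)$ when $v_j=\phi(\theta_j)$. This section is devoted to the following estimate.

\begin{prop}\label{prop:return}
Almost surely, for every $\eta$ there is $\alpha_0>0$ with the following property. Let $\alpha,\beta,u$ be as in Theorem~\ref{thm:main}, and put $T_0=\lceil L^{20}\rceil$ and $T_{k+1}=T_k^3$. Then
$$\frac1{T_k}\int W_{T_k}(\theta)\,dm(\theta)\le7L^{-2}\qquad\text{for all }k\ge0 .$$
\end{prop}

Until \S\ref{subsec:all}, we fix $\theta$, a small $\alpha$, a number $\beta\in[\alpha^{1+\gamma},\alpha]$, a map $u\in\mathcal U_\eta$ and an integer $T\ge L^{20}$. We let $v$ be a noisy sequence of length $n\in\{T,T^3\}$. Every event is understood to include the requirement that $v$ be admissible and, if an initial point $x$ is involved, that $x\in I$. The noise in each coordinate of \eqref{eq:orbit} has standard deviation
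\begin{equation}\label{eq:noise}
\beta\eps_n\ge\exp(-2T^{1/20}-27\log^3T)\ge e^{-T^{1/10}} .
\end{equation}

We shall use two simple observations. First, let $x$ be uniformly distributed in a cube $J\in\mathcal Q_n$, independently of $v$. Then the law of each $x_j$ has density at most $\exp(NT^{3/10})$. For $j=0$ this comes from the size of $J$, and for $j\ge1$ from \eqref{eq:noise}. By Lemma~\ref{lem:cost}(b),
\begin{equation}\label{eq:deep}
\Prob\Big(\max_{j<n}\psi_j>T^{2/5}\Big)
\le CT^3e^{NT^{3/10}}e^{-(T^{2/5}-L)/N}\le e^{-T^{1/3}} .
\end{equation}
Second, let $w(v)\ge0$ be a Borel function, and suppose that $\Prob(S_n>w(v))\le p$ for every choice of $J$. If $W_n>w(v)$, then $S_n>w(v)$ on more than a fraction $1/n$ of some cube. So Markov's inequality, summed over the cubes, gives
\begin{equation}\label{eq:cubes}
\Prob\big(W_n(\theta,v)>w(v)\big)\le Cne^{Nn^{1/10}}p .
\end{equation}

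\subsection{The first scale}

\begin{lem}\label{lem:first}
Let $\alpha$ be small and $n=T=\lceil L^{20}\rceil$. Then
$$\Prob\big(W_T(\theta,v)>T^{3/5}\big)\le T^{-3}.$$
\end{lem}

\begin{proof}
Let $\ell=\lfloor L/10\rfloor$, so that $5^\ell\le\alpha^{-0.161}$.

\medskip
\noindent{\bf Claim.} Fix $x\in I$, a time $t$ with $\ell<t<T$, and an index $i$. Conditionally on all the noise except the $i$th coordinate of $v_{t-\ell-1}$, the probability that $|x_t^i|<2\delta$ is at most $\alpha^{\gamma/2}$.
\medskip

Under this conditioning $x_t^i$ is a function $h(y)$ of $y=x^i_{t-\ell}$. The admissible values of $y$ form an interval of length at most $2A\alpha$. Write $Q=Q_i$. The maps in \eqref{eq:orbit} are $C\alpha$-close to $f$ in the $C^1$ sense, and their derivatives have norm at most $5$. Hence for admissible $y$ and $y_*$,
\begin{equation}\label{eq:close}
|h(y_*)-Q^\ell(y_*)|\le C5^\ell\alpha,\qquad
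|h'(y)-(Q^\ell)'(y_*)|\le C\ell\,25^\ell\alpha\le\tfrac12 .
\end{equation}
Suppose that $|h(y_*)|<2\delta$. Then $|Q^\ell(y_*)|\le\alpha^{1/2}$. If also $|Q^j(y_*)|\le\alpha^{1/2}$ for some $j<\ell$, then
$$|Q^{\ell-j}(0)|\le(1+4^\ell)\alpha^{1/2}\le\alpha^{1/4}\le e^{-\ell}.$$
For $\alpha$ small this contradicts the second condition in \eqref{eq:CE}. So Lemma~\ref{lem:closest} applies to $y_*$, and \eqref{eq:close} gives $|h'|\ge\lambda^\ell/2$ on the whole interval. The set $\{|h|<2\delta\}$ therefore has length at most $8\delta\lambda^{-\ell}\le16\alpha^{1+2\gamma}$. The density of $y$ is at most $(\beta\eps_T)^{-1}\le\alpha^{-1-\gamma}e^{\log^3T}$. Since $\log^3T=o(L)$, the claim follows.

Let $s=\lceil T^{1/8}\rceil$, and note that $(s+1)(\ell+1)\le T^{1/5}$. Suppose that $\langle x_t\rangle<2\delta$ for at least $T^{1/5}$ times $t<T$. Then we can select $s$ of these times with $t_1>\ell$ and $t_{k+1}>t_k+\ell$, together with indices $i_k$ such that $|x_{t_k}^{i_k}|<2\delta$. Fix such times and indices. Condition on all the noise except the $s$ variables named in the claim, and reveal these in order. The $k$th event does not depend on the later variables, so all $s$ events occur with probability at most $\alpha^{\gamma s/2}$. Summing over the choices, the probability of $T^{1/5}$ or more returns is at most
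$$(NT\alpha^{\gamma/2})^s\le e^{-T^{1/8}}.$$
By Lemma~\ref{lem:cost}(a) and \eqref{eq:deep}, for every cube we get $\Prob(S_T>T^{3/5})\le2e^{-T^{1/8}}$. As $1/8>1/10$, the lemma follows from \eqref{eq:cubes}.
\end{proof}

\subsection{Passing to the next scale}

The next lemma uses no expansion property of $f$. Write $v^{(i)}=(v_{iT+j})_{0\le j<T}$.

\begin{lem}\label{lem:step}
Let $\alpha$ be small, $T\ge L^{20}$ and $n=T^3$. Then
$$\Prob\Big(W_n(\theta,v)>\sum_{i=0}^{T^2-1}W_T(\theta_{iT},v^{(i)})+2T^{29/10}\Big)\le n^{-3}.$$
\end{lem}

\begin{proof}
Let $x$ be uniformly distributed in a cube of $\mathcal Q_n$. For $1\le i<T^2$, put
$$Y_i=\big\{y\in I:\min(S_T(\theta_{iT},v^{(i)},y),T^2)>W_T(\theta_{iT},v^{(i)})\big\},$$
and say that the $i$th block {\em fails} if $x_{iT}\in Y_i$.

Condition on $x$ and on all $v_j$ with $j\not\equiv-1\pmod T$. This fixes all the sets $Y_i$. Each of them occupies at most a fraction $1/T$ of every cube in $\mathcal Q_T$. Now reveal $v_{T-1},v_{2T-1},\ldots$ in order. Given the earlier ones, $x_{iT}$ has a Gaussian density $p_i$. By \eqref{eq:noise}, its standard deviation in each coordinate is at least the side of these cubes. So the conditional probability that the $i$th block fails is at most
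$$\frac1T\sum_{J\in\mathcal Q_T}|J|\sup_Jp_i\le\frac{2^N}T .$$
With $s=\lceil T^{3/2}\rceil$, the probability that $s$ or more blocks fail is at most
$$\binom{T^2}s\Big(\frac{2^N}T\Big)^s\le\big(2^Ne\,T^{-1/2}\big)^s\le e^{-T}.$$

Suppose that fewer than $s$ blocks fail and that $\psi_j\le T^{2/5}$ for all $j<n$. Then every block has total cost at most $T^{7/5}<T^2$. Consequently a block $i\ge1$ which does not fail has total cost at most $W_T(\theta_{iT},v^{(i)})$. The other blocks, including the block $i=0$, together cost at most $sT^{7/5}\le2T^{29/10}$.

By \eqref{eq:deep}, we may therefore apply \eqref{eq:cubes} with $p=2e^{-T^{1/3}}$. The probability in the lemma is at most $CT^3\exp(NT^{3/10}-T^{1/3})\le T^{-9}$.
\end{proof}

\subsection{All parameters at once}\label{subsec:all}

\begin{proof}[Proof of Proposition~\ref{prop:return}]
It suffices to let $A$ and $1/\eta$ range over the integers. So we fix them, and prove the assertion almost surely on the event $\sup|\phi|\le A$.

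Let $\alpha_1$ be so small that all the preceding lemmas hold for $\alpha\le\alpha_1$. Let $\Pi_n$ be the set of triples $(\alpha,\beta,u)$ with $\alpha\le\alpha_1$, $L^{20}\le n$, $\beta\in[\alpha^{1+\gamma},\alpha]$ and $u\in\mathcal U_\eta$. We give it the distance
$$|\alpha-\alpha'|+|\beta-\beta'|+\sup_{M\times I}\big(|u-u'|+\|D_xu-D_xu'\|\big).$$

Cover $M\times I$ by finitely many polydiscs which are small compared with $\eta$. On each of them, truncate the Taylor series of $u$ at degree $Cn^3$ and round the coefficients to precision $e^{-Cn^3}$. This shows that for $n$ large, every subset of $\Pi_n$ contains an $e^{-n^3}$-dense set with at most $\exp(n^B)$ elements, where $B=3(q+N)+4$.

Take two triples in $\Pi_n$ at distance at most $e^{-n^3}$, and the same $\theta,v,x$. Up to time $n$, the two orbits \eqref{eq:orbit} differ by at most $C^ne^{-n^3}$, and so do the values of $\Delta$ along them. As a function of $\alpha$, $\langle x\rangle$ and $\Delta$, the quantity $\min(\psi,n^2)$ has Lipschitz constant at most $e^{2n^2}$ in the range considered. So for $k\le n$, the two values of $\min(S_k,k^2)$ differ by at most $1$. Hence the two values of $W_k(\theta,v)$ also differ by at most $1$.

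For each large $T$ we apply Proposition~\ref{prop:transfer} twice:
\begin{itemize}
\item with $n=T$, to the events of Lemma~\ref{lem:first}, the triple ranging over an $e^{-n^3}$-dense subset of $\{\lceil L^{20}\rceil=T\}\subset\Pi_T$;
\item with $n=T^3$, to the events of Lemma~\ref{lem:step}, the triple ranging over an $e^{-n^3}$-dense subset of $\Pi_T\subset\Pi_n$.
\end{itemize}
By the Borel--Cantelli lemma, almost surely both conclusions hold for all large $T$. Since $W_n\le n^2$, the exceptional set of $\theta$ contributes at most $2$ to $\int W_n\,dm$. We now use the invariance of $m$, and pass from the finite sets to arbitrary triples. For all large $T$ we obtain
\begin{align*}
\int W_T\,dm&\le T^{3/5}+3&&\text{if }\lceil L^{20}\rceil=T,\\
\int W_{T^3}\,dm&\le T^2\Big(\int W_T\,dm+1\Big)+2T^{29/10}+3&&\text{if }L^{20}\le T .
\end{align*}
Thus for $\alpha$ small, the numbers $w_k=T_k^{-1}\int W_{T_k}\,dm$ satisfy $w_0\le T_0^{-1/10}$ and $w_{k+1}\le w_k+3T_k^{-1/10}$. It follows that $w_k\le7T_0^{-1/10}\le7L^{-2}$.
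\end{proof}

\section{Exclusion of small invariant sets}

We now combine Proposition~\ref{prop:return} with the inverse branches of \S\ref{subsec:hyp}. Fix a function $\phi$ for which that proposition holds, and $A\ge\sup|\phi|$. Fix also $\eta,\alpha,\beta,u$, with $\alpha$ small and $7L^{-2}\le b/8$.

By Lemma~\ref{lem:cost}(b), $\Delta(\theta,\cdot)$ vanishes only on a null set. So images and preimages of null sets under the fibre maps are null. In particular $F$ is non-singular with respect to $P$. A Borel set $Z$ is called {\em invariant} if $F^{-1}Z=Z$.

\begin{prop}\label{prop:key}
Let $Z$ be an invariant set with $P(Z)>0$. Then:
\begin{enumerate}
\item[(a)] on a subset of $Z$ of positive measure, $\|(D_xf_n)^{-1}\|\le\alpha^{-1}e^{-\chi n}$ for infinitely many $n$;
\item[(b)] $Z$ carries an invariant probability measure which is absolutely continuous with respect to $P$;
\item[(c)] $P(Z)\ge\alpha^{6N}/16$.
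\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (c), up to a null set $M\times I$ is the disjoint union of finitely many invariant sets $Z_i$, each an atom of the invariant $\sigma$-algebra with respect to $P$. By (b), $Z_i$ carries an absolutely continuous invariant probability measure $\mu_i$. It is ergodic because $Z_i$ is an atom. The basin of $\mu_i$ is invariant and meets $Z_i$ in a set of positive measure, so it contains almost all of $Z_i$. Any absolutely continuous ergodic probability measure has a basin of positive measure, and is therefore one of the $\mu_i$. This proves (2).

By Oseledets' theorem, the exponents of $D_xf_n$ exist in $[-\infty,\infty)$ and are constant $\mu_i$-almost everywhere. The set of points where they exist and take these values is invariant, apart from the null set of orbits which meet $\{\Delta=0\}$. So it contains $P$-almost all of $Z_i$. By (a), the smallest exponent is at least $\chi$. This proves (1).
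\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In both cases $g$ has an ergodic invariant probability measure $m$ which is equivalent to Lebesgue measure on $M$ and has a positive exponent \cite{MS}. It satisfies \eqref{eq:D} by \S\ref{subsec:base}. The derivative of $F$ is block triangular, so the exponents of $\mu_i$ are the exponent of $m$ and the $N$ exponents in the $x$-direction. As above, they are attained at almost every point of $Z_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
If $|Z_\theta|>0$, then $|Z_{g\theta}|>0$. By ergodicity of $m$, we have $|Z_\theta|>0$ for almost every $\theta$. Choose $s>0$ with $m\{\theta:|Z_\theta|\ge2s\}\ge3/4$. Let
$$Y^k=Z\cap\{S_{T_k}\le bT_k/2\}.$$
By Proposition~\ref{prop:return} and Markov's inequality, $W_{T_k}(\theta)\le bT_k/2$ on a set of measure at least $3/4$. For such $\theta$, the set of $x\in I$ with $S_{T_k}>bT_k/2$ has measure at most $C/T_k$. Hence for $k$ large,
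\begin{equation}\label{eq:Y}
m\{\theta:|Y^k_\theta|\ge s\}\ge\tfrac12 .
\end{equation}

(a) By \eqref{eq:Y}, the points which belong to infinitely many $Y^k$ form a set of measure at least $s/2$. Apply Lemma~\ref{lem:cost}(c) to them.

(b) Let $\mathcal L$ be the transfer operator of $F$ on $L^1(P)$, and put
$$h_k=\frac1{T_k}\sum_{n=1}^{T_k}\mathcal L^n1_Z,\qquad
h'_k=\frac1{T_k}\sum_{n=1}^{T_k}\mathcal L^n1_{Z\cap H_n}\le h_k .$$
By \eqref{eq:density}, $h'_k\le C_\alpha$. By \eqref{eq:Y} and Lemma~\ref{lem:pliss}, $\int h'_k\,dP\ge s/4$ for $k$ large. Koml\'os' theorem \cite{K} states that a bounded sequence in $L^1$ has a subsequence whose Ces\`aro means converge almost everywhere to an integrable function. Let $\bar h_k\to h$ be such means for the sequence $(h_k)$. Then $h$ vanishes outside $Z$, and by bounded convergence
$$\int h\,dP\ge\lim_k\int\min(\bar h_k,C_\alpha)\,dP\ge s/4 .$$
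For every $R>0$ we have $\mathcal L\min(\bar h_k,R)\le\mathcal L\bar h_k$. Moreover $\|\mathcal L\bar h_k-\bar h_k\|_1\to0$. Letting $k\to\infty$ and then $R\to\infty$, we get $\mathcal Lh\le h$. Since $\mathcal L$ preserves integrals, $\mathcal Lh=h$. Normalizing $h\,dP$ proves (b).

(c) By Lemma~\ref{lem:pliss}, the average of $|(Y^k\cap H_n)_\theta|$ over $1\le n\le T_k$ is at least $|Y^k_\theta|/2$. So $|(Y^k\cap H_n)_\theta|\ge|Y^k_\theta|/4$ for at least a third of these $n$. Together with \eqref{eq:Y}, this gives
\begin{equation}\label{eq:many}
m\{\theta:|(Z\cap H_n)_\theta|\ge s/4\}\ge\tfrac17\qquad\text{for infinitely many }n .
\end{equation}
Choose a compact set $K$ and an open subset $O$ of $M\times\inter I$ such that
$$K\subset Z\cap(M\times\inter I)\subset O,\qquad P(O\setminus K)<10^{-4}s .$$
Take $n$ as in \eqref{eq:many}, and so large that every $n$-cell over $\theta$ which meets $K_\theta$ is contained in $O_\theta$. This is possible by Lemma~\ref{lem:branch}. For $\theta$ in a set of measure at least $1/7-1/100>1/8$, we have
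$$|(O\setminus K)_\theta|\le s/100,\qquad|(K\cap H_n)_\theta|\ge s/5 .$$
Fix such a $\theta$. The $n$-cells which meet $K_\theta$ are disjoint subsets of $O_\theta$, of total measure at least $s/5$. So one of them, say $U$, satisfies $|U\setminus Z_\theta|\le|U|/20$. The map $f_n(\theta,\cdot)$ sends $U$ diffeomorphically onto a cube of side $\alpha^6$, and its Jacobian varies by a factor of at most $2$. Since $Z$ is invariant, $|Z_{g^n\theta}|\ge\alpha^{6N}/2$. Therefore
$$P(Z)=\int|Z_{g^n\theta}|\,dm(\theta)\ge\alpha^{6N}/16 .\qedhere$$
\end{proof}

\begin{thebibliography}{ABV}

\bibitem[A]{A} J. F. Alves, {\em SRB measures for non-hyperbolic systems with multidimensional expansion}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000), 1--32.

\bibitem[ABV]{ABV} J. F. Alves, C. Bonatti and M. Viana, {\em SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. 140 (2000), 351--398.

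\bibitem[AM]{AM} A. Avila and C. G. Moreira, {\em Statistical properties of unimodal maps: the quadratic family}, Ann. of Math. 161 (2005), 831--881.

\bibitem[BV]{BV} V. Baladi and M. Viana, {\em Strong stochastic stability and rate of mixing for unimodal maps}, Ann. Sci. \'Ecole Norm. Sup. 29 (1996), 483--517.

\bibitem[BC]{BC} M. Benedicks and L. Carleson, {\em On iterations of $1-ax^2$ on $(-1,1)$}, Ann. of Math. 122 (1985), 1--25.

\bibitem[BST]{BST} J. Buzzi, O. Sester and M. Tsujii, {\em Weakly expanding skew-products of quadratic maps}, Ergodic Theory Dynam. Systems 23 (2003), 1401--1414.

\bibitem[Ch]{Ch} J. Chan, {\em Method of variations of potential of quasi-periodic Schr\"odinger equations}, Geom. Funct. Anal. 17 (2008), 1416--1478.

\bibitem[Chu]{Chu} V. Chulaevsky, {\em Anderson localization for generic deterministic operators}, arXiv:1101.4892.

\bibitem[GS]{GS} R. Gao and W. Shen, {\em Analytic skew-products of quadratic polynomials over Misiurewicz--Thurston maps}, Discrete Contin. Dyn. Syst. 34 (2014), 2013--2036.

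\bibitem[HS]{HS} W. Huang and W. Shen, {\em Analytic skew products of quadratic polynomials over circle expanding maps}, Nonlinearity 26 (2013), 389--404.

\bibitem[HSY]{HSY} B. Hunt, T. Sauer and J. Yorke, {\em Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992), 217--238.

\bibitem[KN]{KN} G. Keller and T. Nowicki, {\em Spectral theory, zeta functions and the distribution of periodic points for Collet--Eckmann maps}, Comm. Math. Phys. 149 (1992), 31--69.

\bibitem[K]{K} J. Koml\'os, {\em A generalization of a problem of Steinhaus}, Acta Math. Acad. Sci. Hungar. 18 (1967), 217--229.

\bibitem[MS]{MS} W. de Melo and S. van Strien, {\em One-dimensional dynamics}, Springer, 1993.

\bibitem[N]{N} T. Nowicki, {\em A positive Liapunov exponent for the critical value of an $S$-unimodal mapping implies uniform hyperbolicity}, Ergodic Theory Dynam. Systems 8 (1988), 425--435.

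\bibitem[S1]{S1} D. Schnellmann, {\em Non-continuous weakly expanding skew-products of quadratic maps with two positive Lyapunov exponents}, Ergodic Theory Dynam. Systems 28 (2008), 245--266.

\bibitem[S2]{S2} D. Schnellmann, {\em Positive Lyapunov exponents for quadratic skew-products over a Misiurewicz--Thurston map}, Nonlinearity 22 (2009), 2681--2695.

\bibitem[Sh]{Sh} W. Shen, {\em On stochastic stability of non-uniformly expanding interval maps}, Proc. London Math. Soc. 107 (2013), 1091--1134.

\bibitem[T]{T} M. Tsujii, {\em Physical measures for partially hyperbolic surface endomorphisms}, Acta Math. 194 (2005), 37--132.

\bibitem[V]{V} M. Viana, {\em Multidimensional nonhyperbolic attractors}, Publ. Math. Inst. Hautes \'Etudes Sci. 85 (1997), 63--96.

\end{thebibliography}
\end{document}
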